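\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.7,hscale=0.7]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm*}{Theorem}
\newtheorem{cor*}[thm*]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defin*}[thm*]{Definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
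\newcommand{\cR}{\mathcal R}
\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bG}{\mathbb G}
\newcommand{\bL}{\mathbb L}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cell}{/\!\!/}
\newcommand{\sh}{^{\mathrm{sh}}}
\newcommand{\an}{^{\mathrm{an}}}
\newcommand{\alg}{^{\mathrm{alg}}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Quasi-smooth resolutions]{Quasi-smooth resolutions in derived algebraic and $\mathbb C$-analytic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

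\begin{abstract}
We prove a resolution theorem for derived schemes in characteristic zero.
If $X$ has bounded structure sheaf and embeds in a smooth variety, there is a projective morphism $\pi\colon Z\to X$ with $Z$ quasi-smooth and $\mathrm R\pi_*\cO_Z\simeq\cO_X$.
One can choose $Z$ so that finitely many given coherent complexes on $X$ are direct images of line bundles.
We deduce the existence of such resolutions for derived $\bC$-analytic spaces, over relatively compact open subsets of a Stein manifold.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

By the structure theorem of Porta \cite{Porta}, a derived $\bC$-analytic space is assembled from its classical truncation by successive square-zero extensions, just as a derived scheme is.
The homotopy sheaves and the extension classes in this description are arbitrary, and so are the singularities they produce.
In this article we use the same description to resolve these singularities by quasi-smooth ones, without changing coherent cohomology.

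\medskip
\paragraph{\textbf{Overview and organization of the paper}}

A derived scheme is \emph{quasi-smooth} if it is locally the derived zero locus of finitely many functions on a smooth scheme.
Several of the main tools of the subject are built for this case:
\begin{enumerate}
\item virtual fundamental classes \cite{BF};
\item the singular support of coherent sheaves \cite{AG};
\item derived algebraic cobordism \cite{Annala}.
\end{enumerate}
The condition is restrictive.
A classical scheme satisfies it only if it is a local complete intersection, and otherwise its cotangent complex has infinite Tor-amplitude \cite{Avramov}.
Derived moduli spaces attached to varieties of high dimension usually fail it as well.

It is therefore natural to look for an analogue of Hironaka's theorem.
A resolution of a derived scheme $X$ should remember the nilpotent functions and the higher homotopy sheaves of $X$, so we ask that $\cO_X$ be the derived direct image of the structure sheaf of the resolution.
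With a smooth source this forces $X$ to be a classical variety with rational singularities \cite{Kovacs}.
We will see that a quasi-smooth source imposes no condition on the singularities of $X$.

Section~\ref{sec:algebraic} proves this for derived schemes, and Section~\ref{sec:analytic} transfers the result to derived $\bC$-analytic spaces.

\medskip
\paragraph{\textbf{Quasi-smooth resolutions}}

\begin{defin*}
A \emph{quasi-smooth resolution} of $X$ is a projective morphism $\pi\colon Z\to X$ such that $Z$ is quasi-smooth and $\cO_X\to\pi_*\cO_Z$ is an equivalence. Here $\pi_*$ is the derived direct image.
\end{defin*}

The structure sheaf of a quasi-compact quasi-smooth scheme is bounded.
So $X$ can have a resolution only if it is \emph{truncated}, meaning that $\pi_i\cO_X=0$ for $i\gg0$.
Our main result is the converse.

\begin{thm*}[Theorem~\ref{thm:main}]
Let $k$ be a field of characteristic zero, and let $X$ be a derived $k$-scheme almost of finite type which admits a closed immersion into a smooth separated $k$-scheme of finite type.
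Then $X$ has a quasi-smooth resolution if and only if it is truncated.
\end{thm*}

The theorem applies to every classical quasi-projective scheme, and to every Postnikov truncation of a quasi-projective derived scheme.
To our knowledge it is new for classical schemes, and even in dimension zero, where it reads as follows.

\begin{cor*}[Corollary~\ref{cor:consequences}]
Every connective commutative dg $k$-algebra whose total homology is finite dimensional is equivalent to $\mathrm R\Gamma(Z,\cO_Z)$ for some quasi-smooth projective derived scheme $Z$.
\end{cor*}

Two small examples show why $\pi$ must be allowed to have large fibres.
The fat point $\Spec k[x,y]/(x,y)^2$ is resolved by the doubled exceptional divisor in the blow-up of the plane.
The derived point $\Spec(k\oplus k[2])$ is resolved by the derived zero locus of the zero section of $\cO(1,-1)\oplus\cO(-1,1)$ on $\bP^1\times\bP^1$.
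In the second case, the class of degree two is the product of two local classes of degree one, neither of which contributes to global cohomology.

\medskip
\paragraph{\textbf{Coherent sheaves and the analytic case}}

For any resolution, $\pi^*$ embeds $\Perf(X)$ in $\Perf(Z)$ as a full symmetric monoidal subcategory.
One can also make $Z$ account for the complexes on $X$ that are not perfect.

\begin{thm*}[Theorem~\ref{thm:modules}]
Let $X$ be as above and truncated, and let $\cF_1,\dots,\cF_e$ be bounded coherent complexes on $X$.
There is a quasi-smooth resolution $\pi\colon Z\to X$ carrying line bundles $\cL_1,\dots,\cL_e$ with $\pi_*\cL_i\simeq\cF_i$.
\end{thm*}

We prove both theorems over an arbitrary excellent regular base of characteristic zero.
This includes the ring of holomorphic functions on a semianalytic Stein compact.
Combined with the analytic structure theorem for square-zero extensions, it gives:

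\begin{thm*}[Theorem~\ref{thm:analytic}]
Let $X$ be a truncated derived $\bC$-analytic space, embedded as a closed subspace of a Stein manifold $M$.
For every relatively compact open $U\subset M$, the space $X\times_MU$ has a quasi-smooth resolution.
\end{thm*}

\medskip
\paragraph{\textbf{Earlier work}}

The closest result we know is the categorical resolution of Kuznetsov and Lunts \cite{KL}.
They embed the perfect complexes on a classical scheme in a smooth dg category, using a resolution of singularities together with filtrations of the nilradical.
Their resolving object is noncommutative, whereas ours is a derived scheme.
Derived blow-ups were developed by Khan and Rydh \cite{KR}, and Zhao \cite{Zhao} used them to desingularize derived schemes that are quasi-smooth to begin with.
In topology, the theorem of Kan and Thurston \cite{KT} is a useful analogy: every connected space receives a homology equivalence from an aspherical one.

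Computing free resolutions as direct images of Koszul complexes is the geometric technique of Kempf, Lascoux and Weyman \cite{Weyman}.
Our main theorem says that this technique, with iterated Koszul complexes, produces every quotient of a polynomial ring together with its multiplicative structure.
Eisenbud and Schreyer realized complexes of free modules as direct images of vector bundles \cite{ES1}, and removed unwanted terms from Koszul complexes by twisting on products of projective spaces \cite{ES2}.
We use both ideas.
We also use the shearing of graded complexes \cite[\S A.2]{AG}, and a finite approximation of $B\bG_m$ in the spirit of \cite{Totaro}.
The new point is to shear a Rees algebra, so that its parameter acquires positive homological degree, and then to realize that parameter on a quasi-smooth scheme.

\medskip
\paragraph{\textbf{The appendix}}

Appendix~\ref{sec:appendix} contains two cohomology computations.
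The first realizes a truncated polynomial algebra on a generator of degree two.
The second replaces an auxiliary stack by a scheme.

\medskip
\paragraph{\textbf{Conventions}}

All rings contain $\bQ$.
We work with $\infty$-categories and homological indexing, and all functors are derived.
An \emph{algebra} is a commutative algebra object, not necessarily connective.
A complex is \emph{coherent} if it is bounded and has coherent homotopy sheaves; these complexes form the category $\Coh$.
A vector bundle is placed in degree $0$.
A perfect complex has \emph{amplitude $\le 0$} if it is locally a finite complex of vector bundles in degrees $\le0$.
A morphism is \emph{projective} if it is proper and has a relatively ample line bundle.

\section{Resolutions of derived schemes}\label{sec:algebraic}

\subsection{Statements of the main results}

Throughout this section, $M$ is a regular, separated, excellent noetherian $\bQ$-scheme of finite dimension, and $X\to M$ is a closed immersion of derived schemes such that $\cO_X$ is coherent over $M$.
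We write $\cA$ for $\cO_X$ regarded as an algebra on $M$.
Since $M$ is regular, $\cA$ is a perfect complex.
Quasi-smoothness is understood relative to $M$.
When $M$ is smooth over a field, this agrees with the absolute notion.

A derived subscheme $Z$ of a scheme $P$ is an \emph{iterated zero locus} if there is a chain $Z=Z_l\subset\dots\subset Z_0=P$ in which each $Z_i$ is the derived zero locus of a section, over $Z_{i-1}$, of a vector bundle on $P$.

\begin{thm}\label{thm:main}
There are a regular scheme $P$, projective over $M$, and an iterated zero locus $Z\subset P$ such that the direct image of $\cO_Z$ on $M$ is equivalent to $\cA$ as an algebra.
The induced morphism $\pi\colon Z\to X$ is a quasi-smooth resolution.
\end{thm}

\begin{thm}\label{thm:modules}
For any $\cF_1,\dots,\cF_e\in\Coh(X)$ there are a quasi-smooth resolution $\pi\colon Z\to X$ and line bundles $\cL_i$ on $Z$ such that $\pi_*\cL_i\simeq\cF_i$ in $\Coh(X)$.
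\end{thm}

\begin{cor}\label{cor:consequences}
Let $k$ be a field of characteristic zero.
\begin{enumerate}
\item Every connective $k$-algebra $A$ with $\dim_k\pi_*A<\infty$ is equivalent to $\Gamma(Z,\cO_Z)$ for some quasi-smooth projective $Z$.
\item If $M$ is of finite type over $k$, then $X$ has a quasi-smooth resolution such that $\pi^*\colon\QCoh(X)\to\QCoh(Z)$ is fully faithful and $\pi_*\Perf(Z)$ generates $\Coh(X)$ as a thick subcategory.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), embed $\Spec A$ in an affine space and apply Theorem~\ref{thm:main}.
The resolution is projective over $\Spec A$, hence over $k$.

In (2), full faithfulness follows from the projection formula.
The category of coherent complexes on the classical truncation of $X$ has a classical generator \cite[Theorem 7.38]{Rouquier}, whose direct image generates $\Coh(X)$.
Apply Theorem~\ref{thm:modules} to it.
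\end{proof}

Here is the strategy.
An algebra obtained from $\cO_P$ by adjoining finitely many generators is the structure sheaf of an iterated zero locus when all the generators have degree one.
A presentation of $\cA$ typically has infinitely many generators, in unbounded degrees.
We correct this in three steps.
\begin{enumerate}
\item We filter $\cA$ in such a way that it is recovered from a Rees algebra with finitely many generators, all those of degree greater than one having positive weight (\S\S\ref{subsec:divisor}--\ref{subsec:finite}).
\item We give the Rees parameter a large even degree. This lowers every generator of positive weight to degree at most one (\S\ref{subsec:shear}).
\item We trade the generators of degree at most zero for generators of degree one, by attaching cells which are invisible in cohomology (\S\ref{subsec:proof}).
\end{enumerate}

\subsection{Attaching cells}

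Let $\cC$ be an algebra and $\varphi\colon E\to\cC$ a map of complexes.
We write
\[ \cC\cell E\coloneqq\cC\otimes_{\Sym E}\cO \]
and say that it is obtained from $\cC$ by \emph{attaching the cell $E$}.
A map of $\cC$-algebras $\cC\cell E\to\cB$ is the same as a nullhomotopy of $E\to\cB$.
If $\cC$ is connective and $E$ is a vector bundle, then $\Spec(\cC\cell E)$ is the derived zero locus of $\varphi$ in $\Spec\cC$.
The construction and the next lemma apply equally to graded and to filtered complexes.

\begin{lem}\label{lem:cells}
\begin{enumerate}
\item The $\cC$-module $\cC\cell E$ has an exhaustive increasing filtration with quotients $\cC\otimes\Sym^l(E[1])$, $l\ge0$. The step $l\le1$ is $\cofib(\cC\otimes E\to\cC)$.
\item If $E'\to E\to E''$ is a cofibre sequence, there is a map $E''\to\cC\cell E'$ such that $\cC\cell E\simeq(\cC\cell E')\cell E''$.
\end{enumerate}
\end{lem}

\begin{proof}
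For (1), write $\cO\simeq\Sym(\cofib(\mathrm{id}_E))$ and filter this $\Sym E$-module by the degree in $E[1]$.
For (2), the canonical nullhomotopy of $E'\to\cC\cell E'$ factors $E\to\cC\cell E'$ through $E''$.
The two algebras then have the same universal property.
\end{proof}

For a graded complex $K$ we denote by $K_w$ its part of weight $w\in\bZ$.
A \emph{cell of type $(E,w)$} is the complex $E$ placed in weight $w$.

A \emph{filtered complex} on $Y$ is a graded $\cO_Y[t]$-module, with $t$ of weight $-1$.
Equivalently, it is a complex on $Y\times\Theta$, where $\Theta\coloneqq[\bA^1/\bG_m]$.
The functor $\gr K\coloneqq K\otimes_{\bQ[t]}\bQ$ is symmetric monoidal, and $\gr^wK=\cofib(K_{w+1}\to K_w)$.
We write $E\langle w\rangle$ for the free $\cO_Y[t]$-module on $E$ placed in weight $w$, and put
\[ E\{w\}\coloneqq\fib\big(t\colon E\langle w\rangle\to E\langle w+1\rangle\big). \]
Then
\begin{equation}\label{eq:corep}
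\Map(E\{w\},K)\simeq\Map(E,\gr^wK),
\end{equation}
and $\gr E\{w\}$ consists of $E$ in weight $w$ and $E[-1]$ in weight $w+1$.
By Lemma~\ref{lem:cells}(2), attaching $E\{w\}$ amounts to attaching a cell of type $(E[-1],w+1)$ followed by one of type $(E,w)$.
Finally, for $m\ge0$ set
\[ T_m(K)\coloneqq\big(K\otimes_{\bQ[t]}\bQ[t]/(t^{m+1})\big)_0 . \]
This complex has a finite filtration with quotients $\gr^0K,\dots,\gr^mK$, and it is an algebra when $K$ is one.

\begin{defin}
\begin{enumerate}
\item A filtered algebra on $Y$ is \emph{cellular} if it is obtained from $\cO_Y[t]$ by attaching finitely many cells $(E,w)$, for each of which either $E$ is perfect and $w>0$, or $E$ is a line bundle and $w=0$.
\item A graded algebra on $Y$ is \emph{admissible} if it is obtained from $\cO_Y$ by attaching finitely many cells $(E,w)$, for each of which either $E$ is perfect of amplitude $\le0$ and $w>0$, or $E$ is a vector bundle.
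It is \emph{Koszul} if every $E$ is a vector bundle.
\end{enumerate}
\end{defin}

If $E$ is a vector bundle then $\Sym^l(E[1])=0$ for $l\gg0$.
So Lemma~\ref{lem:cells}(1) has the following consequences.
For a cellular $\cC$, each $\gr^w\cC$ is perfect, and it vanishes for $w<0$.
The weights of an admissible algebra are bounded below.
A Koszul algebra is connective and has only finitely many weights.

\subsection{Reduction to the case of a divisor}\label{subsec:divisor}

Embedding $M$ as $M\times\{0\}$ in $M\times\bP^1$, we may assume that $X$ is nowhere dense in $M$.
By principalization (\cite{Hironaka}, and \cite[\S1.1]{Temkin} for excellent schemes), there is a projective birational morphism $\mu\colon M_1\to M$, with $M_1$ regular, such that the ideal of $\pi_0\cA$ generates the ideal of a divisor with strict normal crossings support.
We have $\mu_*\cO_{M_1}\simeq\cO_M$ \cite[Theorem 1.1]{CR}.
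Hence $\mu_*\mu^*\cA\simeq\cA$ as algebras, and $\mu_*\mu^*\cF\simeq\cF$ for every $\cA$-module $\cF$.
Pullback preserves perfect complexes, so $\mu^*\cA$ is coherent.
We may therefore replace $(M,\cA)$ by $(M_1,\mu^*\cA)$ and assume that
\[ \pi_0\cA=\cO_D,\qquad D=\sum_{i=1}^rd_iD_i,\qquad d_i\ge1, \]
where $\sum D_i$ is a strict normal crossings divisor with regular components.

The truncation of $X$ is now quasi-smooth.
However, the sheaves $\pi_i\cA$ need not be perfect over $\cO_D$, and this would lead to infinitely many cells.
To deal with it we introduce the stack
\[ q\colon\cM\coloneqq\Big[\Spec_M\Big(\bigoplus_{a\in\bZ^r}\cO_M\big(-\textstyle\sum_i\max(a_i,0)D_i\big)\Big)\Big/\bG_m^r\Big]\longrightarrow M . \]
If $f_i$ is a local equation of $D_i$, the graded algebra in this formula is
\[ \cO_M[z_1,u_1,\dots,z_r,u_r]/(z_iu_i-f_i), \]
where $u_i$ has the $i$-th basis vector of $\bZ^r$ as its weight and $z_i$ has the opposite weight.
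This algebra is regular, because the $D_i$ cross normally.
Thus coherent complexes on $\cM$ are perfect.
Locally on $M$, they belong to the thick subcategory generated by the twists of $\cO_\cM$ by characters.

Let $H_i$ and $D'_i$ be the divisors $z_i=0$ and $u_i=0$, so that $q^*D_i=H_i+D'_i$.
Put
\[ H\coloneqq\sum H_i,\qquad D'\coloneqq\sum d_iD_i',\qquad a\cdot H\coloneqq\sum a_iH_i\quad(a\in\bZ^r). \]
The complement of $H$ is a copy of $M$.
We denote its inclusion by $j\colon M\to\cM$, so that $qj=\mathrm{id}$ and $j^*D'=D$.
The functor $q_*$ takes the part of weight zero, and
\begin{equation}\label{eq:qpush}
q_*\cO(a\cdot H)=\cO_M\big(-\textstyle\sum_i\max(-a_i,0)D_i\big).
\end{equation}
In particular $q_*\cO(-D')=\cO_M(-D)$, and so $q_*\cO_{D'}=\cO_D$.

\begin{lem}\label{lem:weights}
Let $K$ be a coherent complex on $\cM$.
\begin{enumerate}
\item If all the $a_i$ are large enough, then $q_*K(a\cdot H)\to j^*K$ is an equivalence.
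\item If $K$ is supported on $D'$, then $q_*K(-nH)=0$ for $n\gg0$.
\item For fixed $n\ge1$, we have $q_*\big(K(-lD')\otimes\cO_{nH}\big)=0$ for $l\gg0$.
\end{enumerate}
\end{lem}

\begin{proof}
All the assertions are local on the quasi-compact scheme $M$.
For (1) it is enough to take $K=\cO(b\cdot H)$, and then \eqref{eq:qpush} applies.

For (2) we may assume that $K$ is a finitely generated graded module killed by a power of $u_1\cdots u_r$.
If $n$ is large, its part of weight $(n,\dots,n)$ is spanned over $\cO_M$ by the elements $u_1^{n-b_1}\cdots u_r^{n-b_r}x$, where $x$ is a generator of weight $b$.
These vanish for $n\gg0$.

For (3), write $K(-lD')=K(ld\cdot H)\otimes q^*\cO_M(-lD)$ with $d=(d_1,\dots,d_r)$.
Since every $d_i$ is positive, (1) shows that $q_*K(ld\cdot H-nH)\to q_*K(ld\cdot H)$ is an equivalence for $l\gg0$.
\end{proof}

\subsection{Extending the Postnikov tower}

Let $\iota\colon M\to\cM\times\Theta$ be the open substack on which $t$ and all the $z_i$ are invertible.
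We extend $\cA$ along $\iota$ one square-zero extension at a time, by clearing the denominators of the extension classes.

\begin{lem}\label{lem:denominators}
Let $\cB$ be a connective coherent algebra on $\cM\times\Theta$ with a map $\cB\to\cO_{D'}[t]$, and let $L$ be an almost perfect $\cB$-module.
Let $N$ be a coherent sheaf on $D$ and $\delta\colon\iota^*L\to N[i]$ an $\iota^*\cB$-linear map.
Then there are a coherent sheaf $\widetilde N$ on $D'$ with $q_*\widetilde N\xrightarrow{\sim}j^*\widetilde N=N$, an integer $c\ge1$, and a $\cB$-linear map $L\to\widetilde N\langle c\rangle[i]$ restricting to $\delta$.
\end{lem}

\begin{proof}
Let $N'$ be the underived pullback of $N$ along $D'\to D$.
Then $\iota_*N=\colim_cN'(cH)\langle c\rangle$.
The functor $\Map_\cB(L,-)$ commutes with filtered colimits of modules concentrated in a fixed degree.
Indeed, over an affine open subset of $M$ this is a property of almost perfect graded modules, and the global mapping space is a finite limit of the local ones.
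Hence the map $L\to\iota_*N[i]$ adjoint to $\delta$ factors through $N'(cH)\langle c\rangle[i]$ for all large $c$.
By Lemma~\ref{lem:weights}(1) we can take $\widetilde N=N'(cH)$ with $c\gg0$.
\end{proof}

\begin{prop}\label{prop:extension}
There is a connective coherent algebra $\cR$ on $\cM\times\Theta$, with $\iota^*\cR\simeq\cA$, such that:
\begin{enumerate}
\item $\gr^0\cR\simeq\cO_{D'}$, and $\gr^w\cR=0$ for $w<0$;
\item each $\cR_w$ is coherent on $\cM$ and supported on $D'$, and $\cR_w=0$ for $w\gg0$;
\item the restriction map $q_*\cR_0\to\iota^*\cR$ is an equivalence of algebras.
\end{enumerate}
\end{prop}

\begin{proof}
We construct such an algebra $\cR^{(i)}$ for each $\tau_{\le i}\cA$, together with a map to $\cR^{(0)}\coloneqq\cO_{D'}[t]$.
The algebra $\cR^{(0)}$ has the three properties.

Let $i\ge1$.
By \cite[7.4.1.28]{HA}, $\tau_{\le i}\cA$ is the square-zero extension of $\tau_{\le i-1}\cA$ defined by a derivation
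\[ \delta\colon\bL_{\tau_{\le i-1}\cA/\cO_M}\to\pi_i\cA[i+1]. \]
The algebra $\cR^{(i-1)}$ is almost of finite presentation over the structure sheaf of $\cM\times\Theta$, so its relative cotangent complex $L$ is almost perfect \cite[7.2.4.31, 7.4.3.18]{HA}.
Lemma~\ref{lem:denominators} extends $\delta$ to a derivation $L\to\widetilde N\langle c\rangle[i+1]$.
Let $\cR^{(i)}$ be the corresponding square-zero extension.
It restricts to $\tau_{\le i}\cA$ and sits in a fibre sequence
\[ \widetilde N\langle c\rangle[i]\to\cR^{(i)}\to\cR^{(i-1)} . \]
The filtered sheaf $\widetilde N\langle c\rangle$ equals $\widetilde N$ in weights $\le c$ and vanishes in higher weights.
Since $c\ge1$ and $q_*\widetilde N\simeq\pi_i\cA$, the three properties pass from $\cR^{(i-1)}$ to $\cR^{(i)}$.
As $\cA$ is bounded, we finish after finitely many steps.
\end{proof}

Fix $m,n\ge1$ such that $\cR_{m+1}=0$ and $q_*\cR_0(-nH)=0$.
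By Lemma~\ref{lem:weights}(2), all large enough integers will do.
We obtain equivalences of algebras
\begin{equation}\label{eq:recover}
\cA\simeq q_*\cR_0\simeq q_*\big(T_m(\cR)\otimes\cO_{nH}\big).
\end{equation}

\subsection{Reduction to finitely many cells}\label{subsec:finite}

The right-hand side of \eqref{eq:recover} depends only on a bounded part of $\cR$.
We now approximate that part by a cellular algebra.
Call a complex $K$ on $\cM$ \emph{negligible} if $q_*(K\otimes\cO_{nH})=0$.

\begin{prop}\label{prop:finite}
There are a regular scheme $M'$, a projective morphism $g\colon M'\to M$ and a cellular filtered algebra $\cC$ on $M'$ such that $g_*T_m(\cC)\simeq\cA$ as algebras.
\end{prop}

\begin{proof}
We first construct a cellular algebra $\cB$ on $\cM$ and a map $\cB\to\cR$ whose fibre $K$ has $\gr^wK$ negligible for $0\le w\le m$.
At any stage, \eqref{eq:corep} turns the identity of $E\coloneqq\gr^wK$ into a map $E\{w\}\to K$.
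This is a map $E\{w\}\to\cB$ together with a nullhomotopy in $\cR$, so it produces a new algebra $\cB'=\cB\cell E\{w\}$ over $\cR$.
We call this the \emph{move in weight $w$}, and write $K'$ for the fibre of $\cB'\to\cR$.

\emph{Step 1.}
Start with $\cB=\cO_\cM[t]$ and make the move in weight $0$.
Here $E=\cO(-D')$ is a line bundle, so the new algebra is cellular.
Its $\gr^0$ is $\cO_\cM\cell\cO(-D')=\cO_{D'}$, and this maps isomorphically to $\gr^0\cR$.
From now on $\gr^0\cB=\cO_{D'}$ and $\gr^0K=0$.

\emph{Step 2.}
Let $w\ge1$.
The complex $E=\gr^wK$ is perfect, because $\gr^w\cB$ and $\gr^w\cR$ are.
So the move in weight $w$ gives a cellular algebra.
For $l\ge2$, the associated graded of $\cB\otimes\Sym^l(E\{w\}[1])$ vanishes in weights less than $2w$, and $2w>w$.
By Lemma~\ref{lem:cells}(1), the associated graded of $K'$ therefore agrees in weights $\le w$ with that of $\cofib(\cB\otimes E\{w\}\to K)$.
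Thus nothing changes in weights less than $w$, and
\[ \gr^wK'\simeq\cofib(\cO_{D'}\otimes E\to E). \]
The map on the right is a retraction of the unit $E\to\cO_{D'}\otimes E$, whose cofibre is $E(-D')[1]$.
Hence
\begin{equation}\label{eq:move}
\gr^wK'\simeq(\gr^wK)(-D')[2].
\end{equation}
By Lemma~\ref{lem:weights}(3), finitely many moves in weight $w$ make $\gr^wK$ negligible.
Doing this for $w=1,\dots,m$ in turn gives the required $\cB$.

\emph{Step 3.}
The complex $T_m(K)$ is negligible.
With \eqref{eq:recover}, this gives an equivalence of algebras
\[ q_*T_m(\cB\otimes\cO_{nH})\xrightarrow{\ \sim\ }q_*T_m(\cR\otimes\cO_{nH})\simeq\cA . \]
The algebra $\cB\otimes\cO_{nH}$ is cellular, as it is obtained from $\cB$ by attaching a cell of type $(\cO(-nH),0)$.
In particular $T_m(\cB\otimes\cO_{nH})$ is perfect.
Apply Lemma~\ref{lem:stack} to this complex to obtain $\rho\colon M'\to\cM$, and put $g=q\rho$ and $\cC=\rho^*(\cB\otimes\cO_{nH})$.
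\end{proof}

\subsection{Lowering the cells}\label{subsec:shear}

The cells of $\cC$ lie in arbitrary degrees, but apart from some line bundles they have positive weight.
The next proposition uses the weight to lower their degree.

\begin{prop}\label{prop:shear}
Let $\cC$ be a cellular filtered algebra on a noetherian scheme $Y$, and let $m\ge1$.
For some $N$ there is an admissible graded algebra $\cC'$ on $Y\times\bP^N\times\bP^N$ such that $\pr_*\cC'_0\simeq T_m(\cC)$ as algebras on $Y$.
\end{prop}

\begin{proof}
Choose $s\ge1$ so large that $E[-2sw]$ has amplitude $\le0$ for every cell $(E,w)$ of $\cC$ with $w>0$.
For a graded complex $K$, define $K\sh$ by
\[ (K\sh)_{sw}\coloneqq K_w[-2sw], \]
with zero in the weights not divisible by $s$.
This functor preserves colimits and does not change the part of weight zero.
It is symmetric monoidal, because all the shifts are even \cite[Proposition 6.4]{Antieau}.
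It takes $\bQ[t]$ to the free algebra $\bQ[\tau]$ on a generator of weight $-s$ and degree $2s$, and it takes a cell of type $(E,w)$ to one of type $(E[-2sw],sw)$.

Put $N=sm$.
Lemma~\ref{lem:parameter} provides a Koszul graded algebra $\cG$ on $\bP^N\times\bP^N$ with $\pi_*\Gamma(\cG)=\bQ[y]/(y^{N+1})$, where $y$ has weight $-1$ and degree $2$.
Let $\bQ[\tau]\to\Gamma(\cG)$ send $\tau$ to $y^s$, and set
\[ \cC'\coloneqq\cC\sh\otimes_{\bQ[\tau]}\cG . \]
This algebra is obtained from $\cG$ by attaching the sheared cells of $\cC$, so it is admissible.

The complex $\Gamma(\cG)$ vanishes in weight $-s(m+1)$.
Hence our map extends to a map of algebras $\bQ[\tau]/(\tau^{m+1})\to\Gamma(\cG)$, which is an equivalence in every weight divisible by $s$.
Both $\cC\sh$ and $\bQ[\tau]$ are concentrated in such weights.
By the projection formula,
\[ \pr_*\cC'_0\simeq\big(\cC\sh\otimes_{\bQ[\tau]}\Gamma(\cG)\big)_0\simeq\big(\cC\sh\otimes_{\bQ[\tau]}\bQ[\tau]/(\tau^{m+1})\big)_0\simeq T_m(\cC). \qedhere\]
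\end{proof}

\subsection{The proof of Theorem~\ref{thm:main}}\label{subsec:proof}

It remains to turn the cells of amplitude $\le0$ into vector bundles.
Recall that a regular separated noetherian scheme has an ample family of line bundles \cite[II, 2.2.7.1]{SGA6}.

\begin{lem}\label{lem:generate}
Let $Y$ be a noetherian scheme with an ample family, let $F\in\QCoh(Y)$, and let $\pi_iF\to Q$ be a surjection onto a coherent sheaf.
There are a vector bundle $B$ and a map $B[i]\to F$ such that $B\to Q$ is surjective.
\end{lem}

\begin{proof}
Cover $Y$ by finitely many affine open sets $Y_\sigma$, each the nonvanishing locus of a section $\sigma$ of a line bundle $L$.
We have $\pi_i\Gamma(Y_\sigma,F)=\colim_l\pi_i\Gamma(Y,F\otimes L^l)$.
So finitely many maps $L^{-l}[i]\to F$ generate $Q$ over $Y_\sigma$.
Take the direct sum of all of them.
\end{proof}

\begin{prop}\label{prop:raise}
Let $Y$ be a noetherian scheme with an ample family, and let $\cC$ be an admissible graded algebra on $Y$.
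There are a product $\Pi$ of projective spaces, a Koszul graded algebra $\cK$ on $Y\times\Pi$, and a map of algebras $\pr^*\cC\to\cK$ inducing an equivalence $\cC_0\simeq\pr_*\cK_0$.
\end{prop}

\begin{proof}
The \emph{depth} of a cell $(E,w)$ is the least $h\ge0$ such that $E[h]$ is connective.
A perfect complex of amplitude $\le0$ and depth zero is a vector bundle.
We argue by induction on the sum of the depths of the cells of $\cC$.

Let $(E,w)$ be the first cell of depth $h>0$; in particular $w>0$.
Let $\cB$ be the algebra built from the preceding cells, and $\varphi\colon E\to\cB_w$ the attaching map.
As $\cB$ is Koszul, it is connective, and so $\pi_{-h}\fib(\varphi)\to\pi_{-h}E$ is surjective.
Lemma~\ref{lem:generate} gives a vector bundle $B$ and a map $B[-h]\to E$ which is surjective on $\pi_{-h}$, together with a nullhomotopy of its composite with $\varphi$.

Choose $b\ge1$ such that $\cC$ vanishes in weights less than $-b$.
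On $Y\times\bP^b$ consider the surjection $B'\coloneqq B\boxtimes\cO(-1)^{\oplus(b+1)}\to\pr^*B$, and put
\[ E'\coloneqq\cofib(B'[-h]\to\pr^*E). \]
This perfect complex has amplitude $\le0$, because $h\ge1$, and its depth is less than $h$.
The nullhomotopy extends $\pr^*\varphi$ to $E'$.
Attach $(E',w)$ to $\pr^*\cB$, and then attach the remaining cells of $\cC$ along the composites of their attaching maps.
We obtain an admissible algebra $\cC'$ with a smaller sum of depths, and a map $\pr^*\cC\to\cC'$.

By Lemma~\ref{lem:cells}(2), $\cC'$ is obtained from $\pr^*\cC$ by attaching a single cell of type $(B'[1-h],w)$.
By Lemma~\ref{lem:cells}(1), $\cC'_0$ is therefore filtered with quotients
\[ \Big(\cC_{-lw}\otimes\Sym^l\big(B^{\oplus(b+1)}[2-h]\big)\Big)\boxtimes\cO(-l),\qquad l\ge0 . \]
For $l>b$ the quotient is zero, since $w\ge1$.
For $1\le l\le b$ its direct image on $Y$ is zero, since $\Gamma(\bP^b,\cO(-l))=0$.
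Hence $\cC_0\simeq\pr_*\cC'_0$, and we apply the inductive hypothesis to $\cC'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Propositions~\ref{prop:finite}, \ref{prop:shear} and \ref{prop:raise} in this order.
We obtain a regular scheme $Y$, projective over $M$, and a Koszul graded algebra $\cK$ on $Y$ such that the direct image of $\cK_0$ on $M$ is the algebra $\cA$.

Choose $N\ge1$ so that $\cK$ is concentrated in weights $|w|\le N$, and put $P\coloneqq Y\times\bP^N\times\bP^N$.
Pull $\cK$ back along the morphism $P\to Y\times B\bG_m$ defined by $\cO(1,-1)$.
The result is an ungraded algebra with underlying complex
\[ \bigoplus_w\cK_w\boxtimes\cO(w,-w). \]
It is obtained from $\cO_P$ by attaching vector bundles, so it is the structure sheaf of an iterated zero locus $Z\subset P$.
Since $\cO(w,-w)$ has no cohomology for $0<|w|\le N$, the direct image of $\cO_Z$ on $Y$ is the algebra $\cK_0$.
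Its direct image on $M$ is therefore $\cA$.

As $X=\Spec_M\cA$, this equivalence defines a morphism $\pi\colon Z\to X$ over $M$.
Direct image along $X\to M$ is conservative, so $\cO_X\simeq\pi_*\cO_Z$.
The morphism $\pi$ is projective, because $Z$ is closed in $X\times_MP$.
Finally, $Z\to P$ is quasi-smooth by construction, and $P\to M$ is quasi-smooth because both schemes are regular.
\end{proof}

\subsection{Coherent sheaves}

\begin{proof}[Proof of Theorem~\ref{thm:modules}]
We carry a coherent $\cA$-module $\cF$ through the preceding construction.
The only new requirement is that the auxiliary integers be large enough for $\cF$, so finitely many modules can be treated at once.
The reduction of \S\ref{subsec:divisor} applies to $\cF$, as noted there.

\emph{Step 1.}
Apply Lemma~\ref{lem:denominators} successively to the Postnikov invariants $\tau_{\le i-1}\cF\to\pi_i\cF[i+1]$, taking for $L$ the extension of $\tau_{\le i-1}\cF$ already constructed.
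This gives a coherent $\cR$-module $\cN$ which is a finite extension of shifts of modules $\widetilde N\langle c\rangle$ with $c\ge1$, and which satisfies $q_*\cN_0\simeq\iota^*\cN\simeq\cF$.
Choose $m$ and $n$ large enough that \eqref{eq:recover} also holds for $\cN$.

\emph{Step 2.}
Let $\cB\to\cR$ be as in the proof of Proposition~\ref{prop:finite}.
Starting from $\cP=0$, we build a map of $\cB$-modules $\cP\to\cN$, with fibre $K$.
Initially $\gr^wK=0$ for $w\le0$.
For $w\ge1$ and $E=\gr^wK$, the move in weight $w$ now replaces $\cP$ by $\cofib(\cB\otimes E\{w\}\to\cP)$.
It changes nothing in lower weights, and \eqref{eq:move} holds by the same computation.
After finitely many moves $T_m(K)$ is negligible, and then
\[ q_*T_m(\cP\otimes\cO_{nH})\simeq\cF \]
as modules over $q_*T_m(\cB\otimes\cO_{nH})\simeq\cA$.
By construction $\cP$ is a finite extension of modules $\cB\otimes E\langle w\rangle$, with $E$ perfect and $w>0$.
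Include $T_m(\cP\otimes\cO_{nH})$ among the complexes to which Lemma~\ref{lem:stack} is applied.

\emph{Step 3.}
In Proposition~\ref{prop:shear}, choose $s$ so that $E[-2sw]$ has amplitude $\le0$ for these pairs $(E,w)$ too.
The formula for the direct image obtained there holds for any filtered complex.
Next, extend scalars along the maps of Proposition~\ref{prop:raise}.
Our module is built from free modules of positive weight, so its weights are bounded below by the same $-b$, and the filtration argument applies to it unchanged.
Finally, take $N$ in the last twist large enough for the weights of the module as well.
We obtain a perfect complex $W$ of amplitude $\le0$ on $Z$, with $\pi_*W\simeq\cF$ as $\cO_X$-modules.

\emph{Step 4.}
Suppose that $W$ has depth $h>0$.
By Lemma~\ref{lem:generate}, applied on $P$, there are a vector bundle $B$ on $Z$ and a map $B[-h]\to W$ which is surjective on $\pi_{-h}$.
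On $Z\times\bP^1$, the cofibre of $B\boxtimes\cO(-1)^{\oplus2}[-h]\to\pr^*W$ has amplitude $\le0$, smaller depth, and direct image $W$.
Repeating this, we may assume that $W$ is a vector bundle.
After adding $\cO(-1)$ on one more factor $\bP^1$, we may also assume that its rank is everywhere positive.
Then the bundle of rank one quotients $\bP(W)\to Z$ is smooth and projective, and it takes $\cO$ to $\cO_Z$ and $\cO(1)$ to $W$.
None of these operations affects the direct images of complexes pulled back from earlier stages, so we can perform them for each $\cF_i$ in turn.
\end{proof}

\subsection{A conjecture}

The embedding of $X$ gave us a regular base over which to attach cells, and enough vector bundles to index them.
We expect that it is not needed for the conclusion, but we have not proved this.

\begin{conj}
Every separated truncated derived scheme almost of finite type over a field of characteristic zero has a quasi-smooth resolution, and so does every compact truncated derived $\bC$-analytic space.
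\end{conj}

Two further questions remain open.
When $X$ is classical, we do not know whether $Z$ can be taken classical, hence a local complete intersection: the algebra $\cG$ has higher homotopy in an essential way.
We also do not know what happens in positive characteristic.
Besides principalization, the proof uses characteristic zero in the treatment of symmetric powers, notably in Lemma~\ref{lem:parameter}.

\section{Resolutions of derived $\bC$-analytic spaces}\label{sec:analytic}

We use derived $\bC$-analytic spaces in the sense of \cite{DAGIX}, and write $X\alg$ for the underlying space with its sheaf of algebras.
We need three facts.
\begin{enumerate}
\item[(a)] The functor $(-)\alg$ preserves pullbacks along closed immersions \cite[\S11]{DAGIX}. In particular, the underlying algebra of a derived zero locus is obtained by attaching a vector bundle.
\item[(b)] Each $\mathrm t_{\le i}T\to\mathrm t_{\le i+1}T$ is an analytic square-zero extension, whose underlying algebraic extension is the usual one. See \cite[Corollary 2.6]{Porta} and \cite[Theorem 1.5(6)]{PY}.
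\item[(c)] For a closed immersion $X\to M$, the natural map $\bL_{X\alg/M\alg}\to\bL\an_{X/M}$ is an equivalence \cite[Theorem 1.5(5)]{PY}.
\end{enumerate}

\begin{thm}\label{thm:analytic}
Let $M$ be a Stein manifold, $X\to M$ a closed immersion from a truncated derived $\bC$-analytic space, and $U\subset M$ a relatively compact open subset.
There are a complex manifold $P$, projective over $U$, an iterated zero locus $Z\subset P$, and a morphism of derived $\bC$-analytic spaces $\pi\colon Z\to X_U\coloneqq X\times_MU$ over $U$ such that $\cO\alg_{X_U}\simeq\pi_*\cO\alg_Z$.
\end{thm}

Every derived $\bC$-analytic space embeds locally in a Stein manifold \cite[Lemma 12.13]{DAGIX}, so the theorem applies to all truncated germs.
Theorem~\ref{thm:main} will provide $\pi$ as a morphism of ringed spaces.
The next lemma makes it analytic.

\begin{lem}\label{lem:lift}
Let $X\to M$ be a closed immersion of derived $\bC$-analytic spaces, and let $T$ be a truncated derived $\bC$-analytic space over $M$.
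Then
\[ \Map_{/M}(T,X)\to\Map_{/M\alg}(T\alg,X\alg) \]
is an equivalence.
\end{lem}

\begin{proof}
We argue by induction along the truncations $T_i\coloneqq\mathrm t_{\le i}T$.
For $T_0$, both spaces are contractible if the ideal of $\mathrm t_0X$ vanishes on $T_0$, and both are empty otherwise.

Let $f\colon T_i\to X$ be a morphism over $M$.
By (b), the space of its extensions to $T_{i+1}$ over $M$ is the space of nullhomotopies of an obstruction map
\[ f^*\bL\an_{X/M}\to\pi_{i+1}(\cO\alg_T)[i+2]. \]
The extensions of $f\alg$ are the nullhomotopies of the composite of this map with $f^*\bL_{X\alg/M\alg}\to f^*\bL\an_{X/M}$.
By (c), the two spaces agree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
Choose a semianalytic Stein compact $K\subset M$ whose interior contains $U$.
The ring $\cO(K)$ is noetherian \cite{Frisch}, and it is regular and excellent of finite dimension \cite[\S1]{Bingener}.
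Put $S=\Spec\cO(K)$, and let $h\colon U\to S$ be the canonical flat morphism of locally ringed spaces.
By Cartan's theorems A and B, $\cA\coloneqq\Gamma(K,\cO\alg_X)$ is a connective coherent algebra on $S$, its $\pi_0$ is a quotient of $\cO(K)$, and $h^*\cA\simeq\cO\alg_{X_U}$.

Theorem~\ref{thm:main} gives a regular scheme $P_S$, projective over $S$, and an iterated zero locus $Z_S\subset P_S$ whose structure sheaf has direct image $\cA$.
Let $p\colon P\to U$ be the analytification of $P_S$ over $U$.
Analytification preserves completed local rings, so $P$ is a manifold.
Pull back, one after the other, the vector bundles and the sections that define $Z_S$, and take their analytic derived zero loci.
By (a), we obtain an iterated zero locus $Z\subset P$ such that $\cO\alg_Z$ is the pullback of $\cO_{Z_S}$ along $P\to P_S$.

The relative GAGA theorem \cite[\S4]{Bingener} says that, for a projective $S$-scheme, direct images of coherent complexes commute with analytification.
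Hence the base change map is an equivalence of $\cO_U$-algebras
\[ \cO\alg_{X_U}\simeq h^*\cA\xrightarrow{\ \sim\ }p_*\cO\alg_Z . \]
It defines a morphism $Z\alg\to X_U\alg$ over $U\alg$.
Since $Z$ is truncated, Lemma~\ref{lem:lift} lifts it to the required morphism $\pi$.
\end{proof}

\appendix

\section{Two cohomology computations}\label{sec:appendix}

\subsection{A parameter of degree two}

\begin{lem}\label{lem:parameter}
For every $N\ge1$ there is a Koszul graded algebra $\cG$ on $\bP^N_\bQ\times\bP^N_\bQ$ such that $\pi_*\Gamma(\cG)=\bQ[y]/(y^{N+1})$, with $y$ of weight $-1$ and degree $2$.
\end{lem}

\begin{proof}
Let $V\coloneqq\Omega^1(1)\boxtimes\cO(1)$, a vector bundle of rank $N$.
Attach to $\cO$ the cells $(V,-1)$ and $(V^\vee,0)$ along the zero maps.
The result is
\[ \cG=\bigoplus_{0\le a,b\le N}\big(\Lambda^aV\otimes\Lambda^bV^\vee\big)[a+b], \]
where the summand $(a,b)$ has weight $-a$.
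By the K\"unneth formula,
\[ \Gamma\big(\Lambda^aV\otimes\Lambda^bV^\vee\big)\simeq\mathrm{RHom}\big(\Omega^b(b),\Omega^a(a)\big)\otimes\Gamma\big(\bP^N,\cO(a-b)\big). \]
The bundles $\Omega^N(N),\dots,\Omega^1(1),\cO$ form an exceptional collection \cite{Beilinson}.
So the first factor is zero for $a>b$, and is $\bQ$ for $a=b$.
For $a<b$ the second factor is zero, since $-N\le a-b<0$.
Therefore $\pi_*\Gamma(\cG)$ has as a basis the identity maps of the bundles $\Lambda^aV$, for $0\le a\le N$, lying in weight $-a$ and degree $2a$.
If $y$ is the identity of $V$, then $y^a$ is $\pm a!$ times the identity of $\Lambda^aV$.
\end{proof}

\subsection{Replacing the stack by a scheme}

We keep the notation of \S\ref{subsec:divisor}.

\begin{lem}\label{lem:stack}
Given finitely many perfect complexes $K$ on $\cM$, there are a regular scheme $M'$ and a morphism $\rho\colon M'\to\cM$ such that $q\rho$ is projective and $q_*K\to q_*\rho_*\rho^*K$ is an equivalence for each of them.
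\end{lem}

\begin{proof}
There is an $N\ge1$ such that, locally on $M$, each $K$ lies in the thick subcategory generated by the $\cO(a\cdot H)$ with all $|a_i|\le N$.
It is enough to treat these line bundles.

Fix a linear subspace $\bP^N\subset\bP^{2N}$.
Let $\beta\colon B_i\to M\times\bP^{2N}$ be the blow-up along $D_i\times\bP^N$, with exceptional divisor $E_i$, and let $g_i\colon B_i\to M$ be the projection.
In the standard charts, $B_i$ is smooth either over $M$ or over $\Spec\cO_M[z_i,u_i]/(z_iu_i-f_i)$.
Hence $g_i$ is flat, and $M'\coloneqq B_1\times_M\dots\times_MB_r$ is regular.
The divisor $g_i^*D_i$ is the sum of $E_i$ and an effective divisor.
These decompositions define $\rho\colon M'\to\cM$, with $\rho^*H_i=E_i$.
By \eqref{eq:qpush} and the K\"unneth formula, it remains to show that the natural maps
\[ \cO_M\to g_{i*}\cO(aE_i),\qquad\cO_M(-aD_i)\to g_{i*}\cO(-aE_i) \]
are equivalences for $0\le a\le N$.

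The centre of $\beta$ has codimension $N+1$, so $\beta_*\cO(aE_i)\simeq\cO$ in this range.
This proves the first assertion.
For the second, $\beta_*\cO(-aE_i)=I^a$, where $I$ is the ideal of the centre.
On $D_i\times\bP^N$ we have
\[ I^a/I^{a+1}=\Sym^a\big(\cO(-D_i)\oplus\cO(-1)^{\oplus N}\big). \]
For $a\le N$, only the summand $\cO(-aD_i)|_{D_i}$ has nonzero direct image on $M$.
So the maps $\cO_M(-aD_i)\to\pr_*I^a$ induce equivalences on successive quotients, and the assertion follows by induction on $a$.
\end{proof}

\end{document}
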